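\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\aQp}{\overline{\mathbb{Q}}_p}
\newcommand{\aF}{\overline{\mathbb{F}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ho}{\widehat{\otimes}}
\newcommand{\eps}{\varepsilon}
\newtheorem{prop}{Proposition}
\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}

\title{On the self-dual geometric $p$-adic representations of $G_{\Q}$
of conductor $1$ and dimension at most $5$.}
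\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\emph{Summary.} We prove the conjecture of Fontaine, Mazur and
Langlands for the essentially self-dual $p$-adic representations of
$G_\Q$ of conductor $1$, of dimension at most $5$ and with distinct
Hodge--Tate weights. There is no hypothesis on $p$, on the size of the
weights, on the parity or on the reduction. In particular the theorem
covers regular representations into $\mathrm{GSp}_4$. Up to twist,
exactly eleven irreducible representations of this kind have their
weights in $[0,22]$.

\section{Introduction and statement of the main result.}

Let $p$ be a prime, and fix an isomorphism $\iota:\aQp\simeq\mathbb C$.
We write $G_L$ for the absolute Galois group of a field $L$, and $\eps$
for the cyclotomic character, whose Hodge--Tate weight is $1$.
Representations are continuous. For a $p$-adic representation $\rho$,
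we denote by $\bar\rho$ its semisimplified reduction. The
\emph{monodromy group} of $\rho$ is the Zariski closure of its image.

A representation $\rho:G_\Q\to\GL_n(\aQp)$ is \emph{geometric of
conductor $1$} if it is crystalline at $p$ and unramified at all other
primes. It is \emph{regular} if its $n$ Hodge--Tate weights are
distinct. It is \emph{essentially self-dual} if $\rho^\vee$ is a twist
of $\rho$ by a character; this always holds for $n\le2$.

To a regular algebraic, essentially self-dual, cuspidal representation
$\pi$ of $\GL_n(\mathbb A_\Q)$ one attaches a representation
$r_\iota(\pi)$, which is regular and essentially self-dual. It has
conductor $1$ exactly when $\pi$ is unramified at every prime. The
conjectures of Fontaine--Mazur and Langlands predict that every
irreducible $\rho$ with these three properties is obtained in this way.

Fontaine and Abrashkin excluded irreducible representations of conductor
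$1$ and dimension $>1$ when both $p$ and the weights are very small
(\cite{Fo}, \cite{Ab}). Wintenberger \cite{W} treated dimension $2$ and
weights $(0,k-1)$, for $k=2$ and all $p$, and for $k=4$ and $p\ge7$; see
also Dieulefait \cite{Di}. The odd regular case of dimension $2$ has
since been settled, through Serre's conjecture \cite{KW} and the work of
Kisin, Emerton, Pan, Tung, Zhang and others (see the introduction of
\cite{Th}), the last cases with $p=2$ being in the preprint \cite{OAI}.
Calegari \cite{Cal} excluded even regular representations of dimension
$2$ under hypotheses on $p$ and $\bar\rho$. In higher dimension, the
theorems of \cite{BLGGT} need hypotheses on $p$, on $\bar\rho$ and on
$\rho|_{G_{\Q_p}}$. Unless $\bar\rho$ is assumed automorphic, they give
automorphy only over an unspecified extension of $\Q$. We prove:

\begin{theo}\label{main}
Let $p$ be any prime and let $n\le5$. Let $\rho:G_\Q\to\GL_n(\aQp)$ be
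irreducible, geometric of conductor $1$, regular and essentially
self-dual. Then $\rho\simeq r_\iota(\pi)$ for a regular algebraic,
essentially self-dual, cuspidal representation $\pi$ of
$\GL_n(\mathbb A_\Q)$ which is unramified at every prime.
\end{theo}

The principal new case is that of a monodromy group of type
$\Sp_4$ or $\mathrm{SO}_5$, which cannot be reduced to dimension $2$.

\medskip\noindent\emph{Remark.} One would like to remove the bound on
$n$, the self-duality and the regularity. We do not do so. The bound
$n\le5$ is used only from \ref{mod2} on. The main obstacle to removing
it is Proposition \ref{tate}, which is false in large dimension
(\cite{Dem}).

\medskip
The plan is that of \cite{W} and \cite{Di}: prove potential automorphy,
then move to a small prime. Our small prime is $2$, where the reduction
turns out to be trivial. We therefore need a lifting theorem for all
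$p$, all weights and arbitrary reductions. Knowing no reference in this
generality, we prove what is needed in \ref{local}--\ref{compl}.

The idea that a sufficiently deep congruence can replace hypotheses on
the reduction, with a depth that does not change under suitable base
change, is due to Thorne \cite{Th}, who works in dimension $2$; see also
\cite{DT}. Our proof uses the theorem of Newton and Thorne \cite{NT} on
adjoint Selmer groups and their treatment of Taylor--Wiles primes, which
goes back to Pan. It also uses a lifting process with bounded loss in the
spirit of \cite{FKP}, and Harris's tensor product trick as developed in
\cite{BLGGT}. In section \ref{low} we list the representations of low
weight. In section \ref{two} we allow ramification at $2$.

\section{Proof of Theorem \ref{main}.}

We denote by $E$ a finite extension of $\Q_p$, enlarged whenever
necessary, by $O$ its ring of integers and by $\varpi$ a uniformizer.

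\subsection{Crystalline representations of local Galois groups.}
\label{local}

\subsubsection{Statement.}

Let $K/\Q_p$ be finite. A \emph{family} is a representation
$G_L\to\GL_n(A)$, with $L/K$ finite and $A$ a reduced connected
$E$-affinoid algebra, whose specializations at closed points are
crystalline with the same Hodge--Tate weights. For
$V,V':G_K\to\GL_n(E)$, write $V\sim V'$ if their restrictions to some
open subgroup are joined by a finite chain of families.

This relation is compatible with sums and tensor products. Conjugate
crystalline representations are equivalent. A crystalline extension is
equivalent to the sum of its two terms (scale the extension class). Two
crystalline characters with the same weights are equivalent (their ratio
is unramified; vary its value at Frobenius).

If $V\sim V'$, all the families of a chain become trivial modulo $p$ on
some open subgroup $G_L$. Then $V|_{G_L}$ and $V'|_{G_L}$ lie on one
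connected component of the rigid generic fibre of the crystalline
lifting ring of the trivial representation. This generic fibre is
smooth \cite{Ki}.

\begin{prop}\label{diag}
Let $V$ be potentially crystalline, with distinct Hodge--Tate weights at
each embedding of $K$. After a finite extension of $K$, it is equivalent
to a sum of crystalline characters.
\end{prop}

This is potential diagonalizability in the sense of \cite{BLGGT}; see
\cite{BLL} for earlier cases. By induction it suffices to show that a
crystalline $V$ of dimension $n\ge2$, with distinct weights, is
equivalent to a reducible representation. We fix the $\varphi$-module
$D=D_{\rm cris}(V)$ and move the filtration.

\subsubsection{Paths of lattices.}

Let $X$ be the Fargues--Fontaine curve of $\mathbb C_p^\flat$ with
coefficients $E$. We use the following facts from \cite{FF}. Line
bundles are classified by their degree, $H^0(\cO)=E$ and $H^1(\cO)=0$.
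A semistable bundle of degree $0$ is trivial. After enlarging $E$, any
given bundle is a sum of line bundles. Spaces of sections of coherent
sheaves are Banach spaces. Residue fields of closed points are
algebraically closed untilts of $\mathbb C_p^\flat$; they have residue
field $\aF_p$ and value group $p^\Q$.

The points $\infty_\sigma$ above the usual point $\infty$ are indexed by
the embeddings $\sigma:E\to\mathbb C_p$. Their completed local ring is
$B^+=B^+_{\rm dR}$, with uniformizer $t$. We divide all degrees by
$[E:\Q_p]$, so that they do not change when $E$ grows.

\begin{lemma}\label{leaf}
Let $f_i\in C_i[z]$ be finitely many polynomials which vanish neither at
$0$ nor at $1$, the $C_i$ being residue fields of closed points of $X$.
There is a connected affinoid $\mathrm{Sp}\,A\subset\mathbb A^1_E$
containing $0$ and $1$ such that each $f_i$ is invertible in
$C_i\ho_EA$.
\end{lemma}

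\noindent\emph{Proof.} The roots define finitely many points of the
Berkovich line over $E$. None is on the segment from $0$ to $1$, because
the field of an interior point of this segment has a transcendental
residue field or a value group not contained in $p^\Q$. Take a connected
affinoid neighbourhood of the segment avoiding these points. $\Box$

\medskip
Let $\cE$ be the $G_K$-equivariant bundle attached to $D$. Its sections
away from $\infty$ are $W=(B_{\rm cris}\otimes_{K_0}D)^{\varphi=1}$, and
its completion above $\infty$ is $\Lambda=B^+\otimes_{K_0}D$. For a
$B^+\otimes E$-lattice $\Xi\subset\Lambda[1/t]$, let $\cE_\Xi$ be the
bundle obtained by gluing $W$ and $\Xi$. For
$\Xi_0=\mathrm{Fil}^0(B_{\rm dR}\otimes D)$ it is the trivial bundle
$V\otimes\cO$.

Call $h\in\mathrm{Aut}(\Lambda)$, and the lattice $h\Xi_0$,
\emph{admissible} if $\cE_{h\Xi_0}$ is trivial. Call $h$
\emph{algebraic} if it comes from an automorphism of $L\otimes_{K_0}D$
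with $L/K$ finite. If $h$ has both properties, then
$V_h=H^0(\cE_{h\Xi_0})$ is the crystalline representation of $G_L$
attached to $D$ and the filtration $h\mathrm{Fil}$.

A \emph{path} consists of a connected affinoid
$\mathrm{Sp}\,A\subset\mathbb A^1_E$ containing $0$ and $1$, and of
$h\in\mathrm{Aut}(\Lambda\ho A)$ such that
\begin{equation}\tag{$*$}
W\ho A\longrightarrow(\Lambda[1/t]/\Xi_0)\ho A,\qquad x\mapsto h^{-1}x
\end{equation}
is surjective, with kernel free of rank $n$. Tensor products are
completed on each Banach step. The ends of the path are $h(0)$ and
$h(1)$.

Choose $N$ with $t^N\Lambda\subset\Xi_0\subset t^{-N}\Lambda$. Since
$W+t^{-N}\Lambda=\Lambda[1/t]$, the condition on $(*)$ is equivalent to
the same condition on the map of Banach modules
$$T_h:(W\cap t^{-N}\Lambda)\ho A\to(t^{-N}\Lambda/\Xi_0)\ho A .$$
The target is orthonormalizable, so a surjection splits. The condition
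is therefore open in $h$ modulo $t^{2N}$, and the kernel commutes with
specialization.

\begin{lemma}\label{approx}
If two algebraic admissible elements $h_0,h_1$ are joined by a chain of
paths, then $V_{h_0}\sim V_{h_1}$.
\end{lemma}

\noindent\emph{Proof.} The field $\overline K$ is dense in $B^+$
\cite{Col}. Approximate the intermediate ends by algebraic elements, and
each path by an automorphism $h'$ of $L\otimes_{K_0}D\otimes_EA$, with
$L$ large. A small correction linear in $z$ gives $h'$ the chosen ends.
By openness $h'$ is a path. Now $T_{h'}$ is $G_L$-equivariant, so its
kernel is a representation of $G_L$ on $A^n$. At a closed point $y$, the
bundle $\cE_{h'(y)\Xi_0}$ has degree $0$ and no $H^1$, so it is trivial.
The kernel is thus a family, with fibres $V_{h'(y)}$. $\Box$

\medskip
If $h_0\Xi_0=h_1\Xi_0$ is admissible, then $(1-z)h_0+zh_1$ is a path on
an affinoid where its determinant is invertible (Lemma \ref{leaf}). So
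we may speak of chains of paths between admissible lattices.

\begin{lemma}\label{ranktwo}
Let $\cF$ be a bundle of rank $2$, with completion $\Lambda'$ above
$\infty$. Let $\Xi,\Xi'$ be lattices in one orbit of
$\mathrm{Aut}(\Lambda')$, with $\cF_\Xi$ and $\cF_{\Xi'}$ trivial. Then
there is a path $h$ for $(\cF,\Xi)$ with $h(0)=1$ and $h(1)\Xi=\Xi'$.
\end{lemma}

\noindent\emph{Proof.} Twisting $\cF$ by a divisor above $\infty$, we
may assume that $\Xi\subset\Lambda'$, with cyclic quotient of length
$m_\sigma$ at $\infty_\sigma$. A general $s\in H^0(\cF_\Xi)=E^2$ is a
nowhere vanishing section of $\cF$, and $\Xi=B^+s+t^{m_\sigma}\Lambda'$
at $\infty_\sigma$. Choose $s'$ likewise for $\Xi'$. If $s\wedge s'=0$,
then $\Xi=\Xi'$.

Otherwise let $x_i$ be the zeros of $s\wedge s'$, with residue fields
$C_i$. In the fibre at $x_i$ we have $s'=c_is$ with $c_i\in C_i^\times$.
Put $s_z=(1-z)s+zs'$. Choose $e\in\Lambda'$ such that $(s,e)$ and
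$(s',e)$ are bases. By Lemma \ref{leaf}, we can choose $A$ so that
$1-z+zc_i$ is invertible in $C_i\ho A$ for all $i$, and so that
$(s_z,e)$ is a basis of $\Lambda'\ho A$. Let $h$ send $(s,e)$ to
$(s_z,e)$.

The map $u\mapsto s_z\wedge u$ sends the first of the following exact
sequences to the second:
$$0\to As\oplus As'\to H^0(\cF)\ho A\to
H^0(\cF/(\cO s\oplus\cO s'))\ho A\to0,$$
$$0\to A\,s\wedge s'\to H^0(\det\cF)\ho A\to
H^0(\det\cF/\cO\,s\wedge s')\ho A\to0.$$
It is surjective on the left. The two torsion sheaves on the right are
cyclic of the same length at $x_i$, and there the map is multiplication
by a lift of $1-z+zc_i$; so it is bijective on the right. Hence there is
$u$ such that $s_z\wedge u$ is a given nonzero global section of
$\det\cF_\Xi\simeq\cO$. Then $(s_z,u)$ is a basis both of the sections
away from $\infty$ and of the lattice $h(\Xi\ho A)$. The condition on
$(*)$ follows from the fundamental exact sequence
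$0\to\Q_p\to B_{\rm cris}^{\varphi=1}\to B_{\rm dR}/B^+\to0$. $\Box$

\subsubsection{Proof of Proposition \ref{diag}.}

A \emph{split pair} is an admissible lattice $\Xi$ together with a full
flag of subbundles $\cF_i\subset\cE$, such that:

-- the induced flag of $\cE_\Xi$ has graded pieces of degree $0$;

-- $\Lambda$ has a basis $(e_i)$ adapted to the flag, with
$\Xi=\bigoplus B^+t^{a_{i,\sigma}}e_i$ at each $\infty_\sigma$.

\noindent For fixed $\sigma$ the $a_{i,\sigma}$ are distinct, because
the weights are. The degree $d_i$ of $\cF_i/\cF_{i-1}$ is the average of
the $a_{i,\sigma}$ over $\sigma$.

A general flag of $E$-subspaces of $V$ makes $\Xi_0$ a split pair.
Indeed, at $\infty_\sigma$ take a basis $(f_i)$ of $\Xi_0$ with
$\Lambda=\bigoplus B^+t^{-a_i}f_i$ and $a_1<\dots<a_n$. A general flag
has an adapted basis $f_i'\in f_i+\sum_{j>i}B^+f_j$, and the
$t^{-a_i}f_i'$ form a basis of $\Lambda$.

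We now define a \emph{move}. Fix $i$ and put $\cF=\cF_{i+1}/\cF_{i-1}$.
Let $J$ be the interval whose ends are the averages of
$\min(a_{i,\sigma},a_{i+1,\sigma})$ and of
$\max(a_{i,\sigma},a_{i+1,\sigma})$. It has centre $(d_i+d_{i+1})/2$ and
length at least $1$. Since the induced modification of $\cF$ is trivial,
no line subbundle of $\cF$ has degree greater than $\max J$.

Let $\cL\subset\cF$ be a line subbundle with $\deg\cL\in J$. After
enlarging $E$, we can order the two exponents at each $\sigma$ as
$(a'_\sigma,a''_\sigma)$ so that the $a'_\sigma$ have average $\deg\cL$.
Take a basis $(e',e'')$ of the completion of $\cF$ with $e'$ generating
$\cL$, and put $\Xi'=\langle t^{a'}e',t^{a''}e''\rangle$. Then
$\cF_{\Xi'}$ is an extension of $\cO$ by $\cO$, so it is trivial. Let
the automorphism given by Lemma \ref{ranktwo} act on
$\langle e_i,e_{i+1}\rangle$ and fix the other $e_j$. The condition on
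$(*)$ holds for $\cF_{i-1}$, $\cF$ and $\cE/\cF_{i+1}$, hence for $\cE$.
We obtain a path to a new split pair, in which $\cF_i$ is replaced by
the inverse image of $\cL$.

Fix a small $\eta>0$. After enlarging $E$, the bundle $\cF$ has a line
subbundle of degree at least $(d_i+d_{i+1})/2$. So if
$d_{i+1}-d_i>\eta$, a move increases $\deg\cF_i$ by more than $\eta/2$.
These degrees are bounded above by the Harder--Narasimhan polygon of
$\cE$. After finitely many moves, therefore, $d_{i+1}\le d_i+\eta$ for
all $i$. There are two cases.

Suppose that $d_i-d_{i+1}>n\eta$ for some $i$. Then $d_j>d_k$ whenever
$j\le i<k$. So $\cF_i$ is a step of the Harder--Narasimhan filtration,
and comes from a $\varphi$-submodule $D'\subset D$.

Otherwise the $d_i$, and hence the slopes of $\cE$, differ by at most
$n^2\eta$. As $\eta$ is small, $\cE$ is semistable, say of slope
$\lambda$. Enlarge $E$ so that $D$ has a $\varphi$-submodule $D'$ of
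rank $n-1$. Its bundle $\cE'$ satisfies $\deg\cE/\cE'=\lambda$. For
$i=1,\dots,n-1$ in turn, if $\cF_i\not\subset\cE'$, replace $\cF_i$ by
$\cF_{i+1}\cap\cE'$. This subbundle contains $\cF_{i-1}$, and its degree
lies between $\deg\cF_{i+1}-\lambda$ and $i\lambda$. Thus all the $d_j$
remain $\lambda+O(\eta)$, and each replacement is a move. At the end
$\cF_{n-1}=\cE'$.

In both cases a proper step of the flag comes from $D'$. Approximate
$(e_i)$ by a basis of $L\otimes_{K_0}D$ adapted to $D'$, where $L$
contains all conjugates of $E$, and keep the exponents. By openness,
linear interpolation is a path to the resulting lattice. That lattice is
$h\Xi_0$ with $h$ algebraic. The submodule $D'$ defines a $G_L$-stable
subbundle of degree $0$ of the trivial bundle $\cE_{h\Xi_0}$. So $V_h$
is reducible, and $V\sim V_h$ by Lemma \ref{approx}. $\Box$

\subsection{Polarized representations.}\label{pol}

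Let $F$ be an imaginary CM field, $F^+$ its maximal totally real
subfield and $c\in G_{F^+}$ a complex conjugation. A representation
$r:G_F\to\GL_n(\aQp)$ is \emph{polarized of weight $w$} if there is a
nondegenerate symmetric form with
$$\langle r(g)x,r(cgc)y\rangle=\eps(g)^{-w}\langle x,y\rangle .$$
It then extends to a homomorphism from $G_{F^+}$ to the group $\cG_n$ of
\cite[2.1]{CHT}, whose multiplier is $-1$ on complex conjugations. The
involutions of multiplier $-1$ outside the identity component of $\cG_n$
correspond to invertible symmetric matrices. We write $\ad$ for $M_n$
with the adjoint action of $\cG_n$.

We call $r$ \emph{good} if it is polarized, unramified almost
everywhere, potentially unramified away from $p$, and potentially
crystalline above $p$ with distinct weights at each embedding. Over a CM
or totally real field, \emph{automorphic} means isomorphic to
$r_\iota(\pi)$, with $\pi$ regular algebraic, cuspidal and polarizable.
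We use the following known facts.

\begin{enumerate}
\item[(a)] The representation $r_\iota(\pi)$ is pure, and compatible
with the local Langlands correspondence at all finite places. If
$\pi^c\simeq\pi^\vee$, it is polarized of weight $n-1$
(\cite[2.1]{BLGGT}, \cite{Car}).
\item[(b)] Automorphy is preserved by twisting by algebraic characters.
For representations which stay irreducible, it is preserved by solvable
CM or totally real base change and descent. If $M/F$ is a cyclic CM
extension, $r$ is a polarized representation of $G_M$, and $\Ind_M^Fr$
is irreducible and regular, then $r$ is automorphic if and only if
$\Ind_M^Fr$ is (\cite[2.2 and 4.1]{BLGGT}).
\item[(c)] Suppose that the places of $F^+$ above $p$ split in $F$.
Given integers with $h_\tau+h_{\tau c}=-w$, there is a de Rham character
$\chi$ of $G_F$ with weights $h_\tau$ and $\chi\chi^c=\eps^{-w}$
(\cite[A.2]{BLGGT}). If $\zeta_p\in F$, we can make $\bar\chi$ trivial
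by a Teichm\"uller twist.
\item[(d)] Suppose also that $F/F^+$ is unramified at finite places and
that $4$ divides $[F^+:\Q]$. There is a definite unitary group
$\mathbf U$ of rank $n$, quasi-split at finite places. Conjugate
self-dual $\pi$ descend to it. An eigenform on $\mathbf U$ has a
semisimple regular de Rham representation $r$ with
$r^c\simeq r^\vee\eps^{1-n}$, compatible up to semisimplification with
the local correspondence at split places. It is unramified, or
crystalline, where the level is hyperspecial. If $r$ is irreducible, it
is automorphic (\cite{La}, \cite{Gu}, and (a)).
\end{enumerate}

By a \emph{base change} we mean replacing $F^+$ by a solvable totally
real extension, and $F$ by the compositum. We may prescribe finitely
many completions. We may also require linear disjointness from a given
Galois extension whose group is a compact $p$-adic Lie group
(\cite[4.1.2]{CHT}; such a group has open Frattini subgroup).

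\subsection{A lifting theorem.}\label{lift}

\subsubsection{Statement.}

Call $r$ \emph{large} if the group $r(G_{F(\zeta_{p^\infty})})$ is
irreducible and the elements with distinct eigenvalues are dense in it.
These elements then span $M_n$, so the group is enormous in the sense of
\cite{NT}. Theorem A of \cite{NT} therefore gives
\begin{equation}\label{selmer}
H^1_f(F^+,\ad\,r)=0\quad\text{if $r$ is large, automorphic and of weight
$n-1$.}
\end{equation}

\begin{theo}\label{lifting}
Let $r_0,r_1:G_F\to\GL_n(\aQp)$ be good, large and of weight $n-1$.
Suppose that $\bar r_0\simeq\bar r_1$, and that
$r_0|_{G_{F_v}}\sim r_1|_{G_{F_v}}$ for all $v\mid p$. If $r_1$ is
automorphic, so is $r_0$.
\end{theo}

We first join $r_0$ to $r_1$ by a family of representations of a free
product. We then turn it into a family of Galois representations with
auxiliary ramification, and carry an eigenform along it.

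\subsubsection{A family joining $r_0$ and $r_1$.}

We may assume that the two extensions to $G_{F^+}$ take values in
$\cG_n(O)$ and have the same reduction. Indeed, after enlarging $E$
there is a stable self-dual lattice, namely the midpoint of a stable
lattice and its dual. Suppose that its reduction has a simple isotropic
submodule $Y$. Rescale the three blocks of a basis adapted to
$Y\subset Y^\perp$ by $\varpi^{-1/3},1,\varpi^{1/3}$. The reduction
becomes the orthogonal sum of $Y^\perp/Y$ and the hyperbolic module on
$Y$. Repeating, we reach the sum of a semisimple hyperbolic module and
of a module with no isotropic submodule over $\aF_p$. The latter is an
orthogonal sum of pairwise non-isomorphic simple modules, each with a
form unique up to a scalar. The result depends only on $\bar r_i$, for
$p=2$ as well.

Let $\Delta$ be the image of $G_{F^+}$ under $(r_0,r_1,\eps)$. All base
changes will preserve $\Delta$. After a first one, the conditions of (d)
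hold and the $r_i$ are unramified outside $p$. For each place $v$ of
$F^+$ split in $F$ we choose a place of $F$ above it, and write $G_v$
for its decomposition group. For $v\mid p$, we may assume that
$r_0|_{G_v}$ and $r_1|_{G_v}$ lie on one component of the generic fibre
of the crystalline lifting ring $R_v$ of the trivial representation.
Let $\varrho_v$ be the universal lifting.

Let $\Gamma$ be the profinite completion of a free product of groups of
order $2$, one for each real place, and of finitely many copies of $\Z$.
Map it onto $\Delta$ by sending the involutions to complex conjugations,
and the other generators to topological generators of the image of
$G_F$. The inverse image $\Gamma^0$ of the image of $G_F$ is free
profinite of finite rank. Put $\Gamma^1=\ker(\eps|_{\Gamma^0})$.

Interpolate the matrices of the generators linearly. Symmetric matrices
stay symmetric, so we get $\varrho:\Gamma\to\cG_n(O[[z]])$, with
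constant multiplier, equal to $r_0$ at $z=0$ and to $r_1$ at
$z=\varpi^{1/2}$. Enlarge $O$ so that it contains $\varpi^{1/2}$ and the
eigenvalues of all elements of the $r_i(G_F)$. Put
$$B_0=O[[z]]\ \ho\ \widehat{\bigotimes}_{v\mid p}R_v .$$
The $r_i$ define points $x_0,x_1:B_0\to O$ on one connected component of
its smooth generic fibre.

\begin{lemma}\label{sigma}
There are a finite set $\Sigma\subset\Gamma^1$ and $\delta\in B_0$, with
$x_0(\delta)x_1(\delta)\ne0$, such that:

\emph{(i)} for $\gamma\in\Sigma$, the discriminant of the characteristic
polynomial of $\varrho(\gamma)$ divides $\delta$;

\emph{(ii)} the span of $\varrho(\Sigma)$ contains $\delta M_n(B_0)$;

\emph{(iii)} if $N$ is a $B_0$-module of finite length and
$f:\Gamma^0\to\ad\otimes N(1)$ is a cocycle with
$\tr(\varrho(\gamma)f(\gamma))=0$ for all $\gamma\in\Sigma$, then
$\delta f$ is a coboundary.
\end{lemma}

\noindent\emph{Proof.} The $\gamma$ for which both $r_i(\gamma)$ have
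distinct eigenvalues are dense in $\Gamma^1$. Let $f$ be a cocycle of
$\Gamma^0$ in $\ad\,r_i(1)$, over $E$, with
$\tr(r_i(\gamma)f(\gamma))=0$ for all these $\gamma$. The first order
deformation of $r_i|_{\Gamma^1}$ defined by $f$ has constant trace, so
it is trivial. As $H^1(\Gamma^0/\Gamma^1,E(1))=0$, the cocycle $f$ is a
coboundary.

Finitely many of these $\gamma$ therefore give a set $\Sigma$ such that
both $r_i(\Sigma)$ span $M_n(E)$, and such that the complex of finite
free $B_0$-modules
$$\ad(1)\longrightarrow Z^1(\Gamma^0,\ad(1))\longrightarrow B_0^\Sigma,
\qquad f\mapsto(\tr\,\varrho(\gamma)f(\gamma))_\gamma,$$
is exact in the middle on the fibres over $E$ at $x_0$ and $x_1$. Over
the local rings at these two points, the identity of the middle term is
then null-homotopic. So for each of the three conditions there is an
ideal of suitable $\delta$ contained in neither $\ker x_0$ nor
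$\ker x_1$. Prime avoidance concludes. $\Box$

\medskip
The locus $\delta\ne0$ in our component is connected \cite{Con}, and is
an increasing union of affinoids. So $x_0$ and $x_1$ lie in a smooth
connected affinoid on which $\delta$ is invertible. Its ring $A$ is a
domain. For $\kappa$ large, the element $p^\kappa/\delta$ and the
elements $y/p$, for $y$ in a finite set of generators of
$\fm_{B_0}^\kappa$, are topologically nilpotent in $A$. Let $B\subset A$
be the image of the power series ring over $B_0$ in these elements.

Then $B$ is a complete Noetherian local domain, flat over $O$, to which
$x_0$ and $x_1$ extend. In $B$, the element $\delta$ divides $p^\kappa$.
The image of $B_0$ in $B/p^a$ is finite for every $a$. Put
$$I=\ker x_0\cap\ker x_1\subset B,\qquad e=2\kappa+1,\qquad b=3e+1 .$$
Note that $p^aI=I\cap p^aB$. The ring $B$ and these constants will not
be affected by the next base changes.

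\subsubsection{Passage to Galois representations.}

Let $\Delta_*$ be the image of $\Gamma$ in
$\cG_n(B/p^{2b}I)\times\Delta$. The kernel of $\Delta_*\to\Delta$ is a
finite $p$-group.

\begin{lemma}
After a base change, $G_{F^+}\to\Delta$ lifts to a finitely ramified
surjection $G_{F^+}\to\Delta_*$.
\end{lemma}

\noindent\emph{Proof.} We lift in steps whose kernel $P$ is a simple
$\mathbb F_p$-module. At each step we require complex conjugations to
map to conjugates of the images of the involutions of $\Gamma$. Base
changes are taken disjoint from the field already constructed.

The obstruction in $H^2(F^+,P)$ vanishes at the real places and at
almost all places. After a base change it vanishes at all places. It
then dies in a cyclic base change of degree $p$. Indeed, by
Poitou--Tate duality, restriction on locally trivial classes of $H^2(P)$
is dual to corestriction on locally trivial classes of $H^1(P^\vee(1))$.
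The latter are inflated from the splitting field of $P^\vee(1)$. So they
are restrictions, and their corestrictions are multiples of $p$.

A lift therefore exists. The map
$H^1(F^+,P)\to\bigoplus_{v\mid\infty}H^1(F^+_v,P)$ is surjective
(\cite[9.2]{NSW}), so we can adjust it at the real places. The kernel of
this map is infinite, and contains only finitely many classes unramified
outside a given finite set. If our lift is not surjective, twist it by a
class of this kernel which ramifies at a new prime. Its image then meets
$P$ nontrivially, hence contains $P$. $\Box$

\medskip
Let $\varrho_*:G_{F^+}\to\cG_n(B/p^{2b}I)$ be the resulting
homomorphism. We keep the notation $\varrho_v$ for the restrictions of
the local liftings to the new decomposition groups. (By disjointness,
these can be chosen conjugate to subgroups of the old ones by elements
with trivial image in $\Delta$.) Make one more base change, preserving
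$\Delta_*$, after which $\varrho_*$ is unramified outside $p$, and
$\varrho_*|_{G_v}$ and $\varrho_v$ are trivial modulo $p^{2b}$ for
$v\mid p$. They agree modulo $I$, so they agree modulo $p^{2b}I$. The
field $F$ is now fixed.

Let $K$ be the finite extension of $F$ cut out by $\varrho_*$ and $\eps$
modulo $p^b$. Let $K'$ be its maximal abelian extension of exponent
$p^b$ unramified outside $p$, which is finite. Consider the elements of
$G_{F(\zeta_{p^\infty})}$ whose image under $\varrho_*$ modulo $p^b$ lies
in $\varrho(\Sigma)$. Let $\sigma_1,\dots,\sigma_q$ be all their images
in $\Gal(K'/F)$. For each $m$, choose a set $Q_m$ of $q$ places of
$F^+$, split in $F$, with Frobenius elements $\sigma_1,\dots,\sigma_q$
and norms $q_v\equiv1\pmod{p^m}$.

\begin{lemma}\label{dual}
Let $N$ be a $B/p^b$-module of finite length. Every class in
$H^1(F^+,\ad\otimes N(1))$ which is unramified outside $p$ and trivial
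at $Q_m$ is killed by $p^e$.
\end{lemma}

\noindent\emph{Proof.} A cocycle $f$ representing it factors through
$\Gal(K'/F^+)$. Let $\gamma\in\Sigma$, and let $\sigma\in G_F$ have the
same image in $\Delta_*$. Triviality at $Q_m$ gives
$f(\sigma)\in(\sigma-1)(\ad\otimes N(1))$, so
$\tr(\varrho(\gamma)f(\sigma))=0$. The same holds for $\tau\sigma$ if
$\tau$ has trivial image in $\Delta_*$. Hence
$\tr(\varrho(\gamma)f(\tau))=0$ for all $\gamma\in\Sigma$, and
$p^\kappa f(\tau)=0$ by Lemma \ref{sigma}(ii). Thus $p^\kappa f$ comes
from $\Delta_*$. By Lemma \ref{sigma}(iii), $p^{2\kappa}f$ is a
coboundary on $G_F$, which has index $2$. $\Box$

\begin{lemma}\label{newton}
For $2b\le a\le m-b$, there is a homomorphism
$\varrho_{a,m}:G_{F^+}\to\cG_n(B/p^aI)$ with the same multiplier as the
$r_i$, unramified outside $p$ and $Q_m$, congruent to $\varrho_*$ modulo
$p^bI$, and conjugate to $\varrho_v$ on $G_v$ for each $v\mid p$.
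\end{lemma}

\noindent\emph{Proof.} For $a=2b$ take $\varrho_*$. Put
$Y=\ad\otimes I/p^bI$. For $a'\ge b$, the problem of lifting from
$B/p^{a'}I$ to $B/p^{a'+b}I$ has coefficient module $Y$. Passing from
$a'$ to $a'-e$ multiplies cohomology classes by $p^e$.

We use the cohomology of the Galois group unramified outside $p$, $Q_m$
and $\infty$. Apply Poitou--Tate duality and Lemma \ref{dual} to the
finite quotients of $I/p^bI$, and pass to the limit. We find that $p^e$
kills the locally trivial classes of $H^2(Y)$, and also the cokernel of
$H^1(Y)\to\bigoplus_{v\mid p}H^1(G_v,Y)$.

We claim that $\varrho_{a,m}$ modulo $p^{a-e}I$ lifts locally to
$B/p^mI$. Above $p$, use $\varrho_v$. At a real place, lift a symmetric
matrix. At $v\in Q_m$, lift the images of Frobenius and of a tame
generator to matrices $\Phi$ and $1+Z$ over $B$, with $Z\in M_n(p^bI)$.
Let $T$ be the operator $[\Phi,\,\cdot\,]$. Since
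$q_v\equiv1\pmod{p^m}$, the tame relation gives $TZ\in M_n(p^aI)$. Let
$\alpha_i$ be the eigenvalues of $\Phi$, and put
$g(X)=\prod_{i\ne j}(X-\alpha_i+\alpha_j)$. Up to sign $g(0)$ is the
discriminant, which divides $p^\kappa$ by Lemma \ref{sigma}(i), as
$b>\kappa$. We have $Tg(T)=0$. So $Z'=g(T)Z/g(0)$ commutes with $\Phi$,
and $Z'\equiv Z$ modulo $p^{a-\kappa}I$. The pair $(\Phi,1+Z')$ is the
required lift.

The obstruction at $a'=a-e$ is thus locally trivial. Hence
$\varrho_{a,m}$ modulo $p^{a-2e}I$ lifts globally to $B/p^{a-2e+b}I$. At
each $v\mid p$, this lift differs from a conjugate of $\varrho_v$ by a
class in $H^1(G_v,Y)$. On passing to $a'=a-3e$, these classes come from
a global class, by which we correct the lift. Since $a-3e+b=a+1$ and
$a-3e\ge b$, we have obtained $\varrho_{a+1,m}$. $\Box$

\subsubsection{Deformation rings and automorphic forms.}

Fix a split place $v_0\nmid p$, outside all the $Q_m$. Let $U$ be a
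level for $\mathbf U$ which is hyperspecial away from $v_0$ and
torsion-free at $v_0$. Consider $O$-valued forms of the weight of $r_1$,
localized at the maximal ideal of $\bar r_1$. Let $H$ be the module of
level $U$, and $H_m^{\rm Iw}$ the module with Iwahori level at $Q_m$.
Let $H_m$ be the module whose level at $v\in Q_m$ is the kernel of the
map from the Iwahori subgroup onto $(\Z/p^m)^n$ given by the diagonal
entries. As $U$ is small, $H_m$ is free over
$\cS_m=O[(\Z/p^m)^{nq}]$, with coinvariants $H_m^{\rm Iw}$
(\cite[3.3]{CHT}).

Let $\Pi_m$ be the Galois group over $F$ of the maximal pro-$p$
extension of $F(\bar r_1,\zeta_p)$ unramified outside $p$, $v_0$ and
$Q_m$. Define $\Pi$ in the same way without $Q_m$. For $v\in Q_m$, let
$\phi_v,\tau_v\in\Pi_m$ be a Frobenius element and a generator of
inertia.

For $v\mid p$, let $\mathfrak c_v\subset O[[G_v]]$ be the common
annihilator of the crystalline representations whose weights lie in a
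fixed interval containing those of $r_1$. A representation killed by
$\mathfrak c_v$ is crystalline. Indeed, by compactness the finite
quotients of a stable lattice are subquotients of such crystalline
representations, and Liu's theorem \cite{Liu} applies.

Take the universal deformation ring of the group determinant of
$\bar r_1$ on $\Pi_m$ \cite{Ch}, with trace $\mathrm T$. Let $P_m$ be
its quotient by the relations
$$\mathrm T(cgc)=\eps(g)^{1-n}\mathrm T(g^{-1}),\qquad
\mathrm T(gy)=0\qquad(g\in\Pi_m,\ y\in\mathfrak c_v).$$
The second is a variant of the condition of Wake and Wang-Erickson used
in \cite{NT}. Let $R_m$ be the finite $P_m$-algebra obtained by
adjoining $\alpha_{v,j}$ and $d_{v,j}$, for $v\in Q_m$ and $1\le j\le n$,
subject to
\begin{equation}\label{rel}
\det(X-\phi_v^k\tau_v^l)=\prod_j(X-\alpha_{v,j}^kd_{v,j}^l)
\qquad(0\le k\le n,\ l=0,1).
\end{equation}
It is an algebra over $\cS=O[[d_{v,j}-1]]$. By (d), $P_m$ acts on $H_m$
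through the unramified Hecke algebra. This action extends to $R_m$. The
$\alpha_{v,j}$ and $d_{v,j}$ act by the Bernstein operators of the
diagonal torus attached to $\phi_v$ and $\tau_v$, and (\ref{rel}) is
local-global compatibility (\cite[2.2]{ACC}). In particular $\cS$ acts
through $\cS_m$.

Fix a non-principal ultrafilter on the integers $m$; ``almost all''
refers to it. Identify the sets $Q_m$ with $\{1,\dots,q\}$. The groups
$\Pi_m$ have a bounded number of topological generators, hence so do the
rings $P_m$ and $R_m$. For each $k$, the quotient of $\Pi_m$ by the
intersection of its open subgroups of index $\le k$ has bounded order.
So do $P_m/\fm_{P_m}^k$ and $R_m/\fm_{P_m}^kR_m$. These finite objects,
with their structures, are thus the same for almost all $m$. Their
limits over $k$ are a topologically finitely generated group
$\Pi_\infty$ and Noetherian rings $P_\infty$ and $R_\infty$, with a
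determinant satisfying the same relations. In $\Pi_\infty$ the elements
$\phi_v$ and $\tau_v$ commute. The quotient of $\Pi_\infty$ by the
closed normal subgroup generated by the $\tau_v$ and $c\tau_vc$ is
$\Pi$.

The homomorphisms $\varrho_{m-b,m}$ have a limit
$\varrho_\infty:\Pi_\infty\to\GL_n(B)$, which specializes to $r_i$ at
$x_i$. It defines a map $P_\infty\to B$. Adjoin to $B$, in an algebraic
closure of its fraction field, the eigenvalues of the commuting matrices
$\varrho_\infty(\phi_v)$ and $\varrho_\infty(\tau_v)$. The new ring,
still written $B$, is a complete local domain, and the $x_i$ extend to
it with values in $O$. We obtain a map $R_\infty\to B$. We have
$x_i(d_{v,j})=1$. For fixed $i$ and $v$ the $x_i(\alpha_{v,j})$ are
distinct, since the discriminant divides $p^\kappa$.

\begin{lemma}\label{omega}
There is $f\in B$ with $x_1(f)\ne0$ which kills the module
$\Omega_{R_\infty/\cS}\otimes_{R_\infty}B$ of continuous differentials.
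\end{lemma}

\noindent\emph{Proof.} We must show that a map
$R_\infty\to E[t]/(t^2)$ which lifts $x_1$ and sends each $d_{v,j}$ to
$1$ is constant. As $r_1$ is absolutely irreducible, its determinant
comes from a deformation $\tilde r$ of $r_1$ \cite[2.22]{Ch}, and
$\tilde r^c\simeq\tilde r^\vee\eps^{1-n}$.

Write $\tilde r(\tau_v)=1+tZ$. Then $Z$ commutes with $r_1(\phi_v)$, and
(\ref{rel}) gives $\tr(r_1(\phi_v)^kZ)=0$ for $k<n$. As $r_1(\phi_v)$
has distinct eigenvalues, $Z=0$. By duality $\tilde r(c\tau_vc)=1$ too,
so $\tilde r$ factors through $\Pi$. The trace form is nondegenerate, so
$\mathfrak c_v$ kills $\tilde r$, which is thus crystalline above $p$.
At $v_0$ every class of $H^1(G_{v_0},\ad\,r_1)$ is unramified, by
purity. The class of $\tilde r$ therefore lies in
$H^1_f(F^+,\ad\,r_1)$, which is zero by (\ref{selmer}). So the
determinant is constant, and so are the simple roots $\alpha_{v,j}$.
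$\Box$

\medskip
Say that a vector of a free $O/\varpi^k$-module has \emph{depth $\le j$}
if the ideal generated by its coordinates contains $\varpi^j$.

\begin{lemma}\label{old}
There is a constant $j_0$ such that the following holds for $i=0,1$, for
every $k$ and for almost all $m$. If $H/\varpi^k$ has a vector of depth
$\le j$ on which $P_m$ acts by $x_i$, then $H^{\rm Iw}_m/\varpi^k$ has a
vector of depth $\le j+j_0$ on which $R_m$ acts by $x_i$. The same holds
in the opposite direction.
\end{lemma}

\noindent\emph{Proof.} Modulo $\varpi^k$ and for $m$ large, the
Iwahori--Hecke algebra at $Q_m$ is the group algebra of
$(\Z^n\rtimes\mathfrak S_n)^q$, with the $\alpha_{v,j}$ as a basis of
$\Z^{nq}$ (see \cite[\S3]{NT}). The group $\mathfrak S_n^q$ fixes
$H/\varpi^k$, and the sum $s$ of its elements maps
$H_m^{\rm Iw}/\varpi^k$ to $H/\varpi^k$. Symmetric polynomials in the
$\alpha_{v,j}$ act through $P_m$.

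Choose a polynomial $\theta\in O[\alpha_{v,j}]$ with value
$\varpi^{j_0}$ at $x_i(\alpha)$ and value $0$ at its other permutations.
The quotient of $O[\alpha_{v,j}]$ obtained by giving the symmetric
polynomials their values at $x_i$ is reduced and $O$-flat. So
$(\alpha_{v,j}-x_i(\alpha_{v,j}))\theta$ is zero in it. If $y$ is a
vector of the first kind, then $\theta y$ is of the second kind, and
$s\theta y=\varpi^{j_0}y$. If $y$ is of the second kind, then $sy$ is of
the first kind, and $\theta sy=\varpi^{j_0}y$. $\Box$

\subsubsection{End of the proof of Theorem \ref{lifting}.}

Put $B_k=B/\fm_B^k$ for $k\ge1$. For each $k$ choose $m$ so that:

-- the map $R_\infty\to B_k$ comes from a map $R_m\to B_k$, and
$\Omega_{R_m/\cS}\otimes B_k=\Omega_{R_\infty/\cS}\otimes B_k$;

-- the map $\cS\to B_k$ factors through $\cS_m$;

-- Lemma \ref{old} holds modulo $\varpi^l$ for all $l\le k$.

\noindent Let $J$ be the kernel of $R_m\otimes_\cS B_k\to B_k$. It has
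$g$ generators, with $g$ independent of $k$. By Lemma \ref{omega}, $f$
kills $J/J^2$. The determinant trick gives $u\equiv f^g\pmod J$ with
$uJ=0$.

The module $H_m\otimes_\cS B_k$ is free over $B_k$, and its fibre at
either $x_i$ is $H_m^{\rm Iw}/\varpi^k$. Since $r_1$ is automorphic,
Lemma \ref{old} gives an eigenvector for $x_1$, of depth $\le j_0$, in
the fibre at $x_1$. Lift it and apply $u$. We get
$y_k\in H_m\otimes_\cS B_k$, on which $R_m$ acts through $R_m\to B_k$.
Let $\fb_k\supset\fm_B^k$ be the ideal of $B$ generated by its
coordinates. Then $x_1(\fb_k)$ contains $\varpi^{j_0}x_1(f)^g$.

Along a subsequence the $\fb_k$ converge to an ideal $\fb$, in the sense
that $\fb_k+\fm_B^j=\fb+\fm_B^j$ for $k$ large with respect to $j$. We
have $x_1(\fb)\neq0$, so $\fb\ne0$. As $B$ is a domain, Nakayama's lemma
gives $\fb\otimes_{B,x_0}E\ne0$. Hence there is a surjection
$\ell:\fb\to O$ which is $B$-linear through $x_0$.

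Given $l$, the Artin--Rees lemma provides $j\ge l$ with
$\ell(\fb\cap\fm_B^j)\subset\varpi^lO$. For $k$ large, the image of
$y_k$ in $H_m\otimes_\cS B_j$ lies in the submodule
$H_m\otimes_\cS\fb/(\fb\cap\fm_B^j)$, and its coordinates generate
$\fb/(\fb\cap\fm_B^j)$. Here we use the freeness of $H_m$ over $\cS_m$.
Applying $\ell$, we get a vector of depth $0$ in
$H_m^{\rm Iw}/\varpi^l$ on which $R_m$ acts by $x_0$.

By Lemma \ref{old}, for every $l$ the module $H/\varpi^l$ has a vector
of depth $\le j_0$ with the Hecke eigenvalues of $r_0$. This includes
the eigenvalues at $Q_m$, because the determinant acting on $H$ factors
through $\Pi$. Now $H$ is a fixed finite free $O$-module. By compactness
it contains a nonzero eigenvector with these eigenvalues. By (d) and
(b), $r_0$ is automorphic. $\Box$

\subsection{Two complements.}\label{compl}

The first removes the local hypothesis of Theorem \ref{lifting}.

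\begin{prop}\label{tensor}
Suppose that $\zeta_p\in F$. Let $r,r'$ be good irreducible
representations of $G_F$, of dimensions $n,n'$, whose projective
monodromy groups are connected. Suppose that $r\otimes r'$ has distinct
weights at each embedding. Let $M,M'$ be the composita of $F$ with
totally real cyclic extensions of $F^+$ of degrees $n',n$. Suppose that
they are split above $p$, and that each is linearly disjoint from
$F(\zeta_{p^\infty})$. Suppose finally that
$$\overline{r\otimes\Ind_M^F\chi_0}\simeq
\overline{r'\otimes\Ind_{M'}^F1}$$
for a character $\chi_0$ of finite order with $\chi_0\chi_0^c=1$. If
$r'$ is automorphic, so is $r$.
\end{prop}

\noindent\emph{Proof.} Let $w,w'$ be the weights of the polarizations.
By Proposition \ref{diag} and a base change, we may assume that the
places $v\mid p$ split in $F/F^+$, and that
$r|_{G_v}\sim\bigoplus\psi_{v,j}$ and
$r'|_{G_v}\sim\bigoplus\psi'_{v,j}$ with crystalline characters.

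Let $\sigma$ generate $\Gal(M/F)$. By (c) there is a character $\chi$ of
$G_M$, with $\bar\chi=\bar\chi_0$ and $\chi\chi^c=\eps^{-w'}$, such that
$\chi^{\sigma^j}|_{G_v}$ has the weights of $\psi'_{v,j}$ for
$0\le j<n'$. We number the $\psi'_{v,j}$ so that, at one embedding, the
weights increase with $j$. Choose $\chi'$ on $G_{M'}$ likewise, with
$\bar\chi'=1$, $\chi'\chi'^c=\eps^{-w}$ and the weights of the
$\psi_{v,j}$. Put
$$s=\Ind_M^F\chi,\qquad r_0=r\otimes s,\qquad
r_1=r'\otimes\Ind_{M'}^F\chi'.$$
The $r_i$ are good of weight $w+w'$ and have the same reduction. Above
$p$, both are equivalent to $r\otimes r'$. A common twist makes their
weight $nn'-1$. If they are large, then (b) and Theorem \ref{lifting}
show in turn that $r_1$, $r_0$ and $r$ are automorphic. We check that
$r_0$ is large; the proof for $r_1$ is the same.

Put $G'=G_{F(\zeta_{p^\infty})}$. Let $g\in G'$ have order $d$ in
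$\Gal(M/F)$. The eigenvalues of $s(g)$ are the $d$-th roots of the
numbers $\chi^{\sigma^j}(g^d)$, for $0\le j<n'/d$. Multiplying $g$ by
$g'\in G'\cap G_M$ multiplies these numbers by $\chi_j(g')$, where
$\chi_j$ is the product of the $\chi^{\sigma^i}$ with
$i\equiv j\pmod{n'/d}$. By our numbering, for $j\neq k$ the ratio
$\chi_j/\chi_k$ has a nonzero weight. It is inverted by $c$, whereas $c$
acts trivially on the cyclotomic Galois group. So it has infinite order
on $G'\cap G_M$. It follows that $s|_{G'}$ is irreducible, and that
$s(g)$ has distinct eigenvalues for $g$ in a dense subset of $G'$.

Let $\mathbf D$ be the derived group of the monodromy group of $r$. It
is connected, semisimple and irreducible, and
$r(G_F)\subset\mathbb G_m\mathbf D$. By regularity and Sen's theorem, it
has a cocharacter with distinct weights. Taking double commutators, we
see that the Zariski closure of $(r,s)(G')$ contains $\mathbf D\times1$.
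So $r_0|_{G'}$ is irreducible. Moreover each component of this closure
contains a set $a\mathbf D\times\{s(g)\}$, where $a$ is a scalar and
$s(g)$ has distinct eigenvalues. A general point of the cocharacter then
gives distinct eigenvalues on the tensor product. The image of any
nonempty open subset of $G'$ is Zariski dense in some component. Hence
$r_0$ is large. $\Box$

\medskip
The second complement supplies a suitable $r'$. The change of type is
the one familiar from the work of Skinner--Wiles and Taylor.

\begin{prop}\label{choice}
Let $\pi$ be a regular algebraic, conjugate self-dual, cuspidal
representation of $\GL_N(\mathbb A_F)$, and let $h>0$. After a base
change, there is a good automorphic $r'$ with
$\bar r'\simeq\overline{r_\iota(\pi)}$, whose monodromy group contains
$\SL_N$, and whose weights at each embedding differ by more than $h$.
\end{prop}

\noindent\emph{Proof.} After a base change, the conditions of (d) hold,
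$\pi$ is still cuspidal, and it has Iwahori fixed vectors everywhere. We
may also assume that it is unramified outside a set $S$ of split places
containing those above $p$, and that $q_v\equiv1\pmod{p^N}$ for the
other $v\in S$.

For $v\in S$ we choose an open compact subgroup $U_v$ and a character
$\theta_v$ of $U_v$ of $p$-power order. If $v\nmid p$, take the Iwahori
subgroup and $N$ distinct characters of $p$-power order of the residue
field. If $v\mid p$, fix a torsion-free principal congruence subgroup
$K(a)$. Take $N$ characters of the units, of $p$-power order, whose
ratios have conductor greater than $2a+1$. Let $(J_v,\theta_v)$ be the
associated principal series type (\cite{Ho}, \cite{Ro}), and put
$U_v=J_v\cap K(a)$. The quotient $J_v/U_v$ is the diagonal torus modulo
$\varpi_v^a$. So a representation containing $\theta_v|_{U_v}$ contains
the type of a twist of our characters by characters of conductor at most
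$a$.

In both cases, an irreducible representation containing
$(U_v,\theta_v)$ is a principal series whose $N$ characters are distinct
on the units, and these restrictions lie in a fixed finite set. Its
monodromy operator is zero. Take $U$ hyperspecial outside $S$.

Consider the forms of type $(U,\theta)$ with coefficients in an
algebraic representation $V_\lambda$. Modulo $\varpi$, the $U$-module
$V_\lambda\otimes\theta$ is a successive extension of trivial modules,
and $U$ is small. So the proportion of these forms with reduction
$\overline{r_\iota(\pi)}$ is independent of $\lambda$ and $\theta$. It
is positive, because $\pi$ has $U$-fixed vectors. Let $\lambda$ tend to
infinity away from all walls, in such a way that at each embedding the
differences between pairs of distinct Hodge--Tate weights are all
distinct.

Let $L$ be the compositum of the finitely many extensions of $F$ of
degree $\le N!$ unramified outside $S$. Let $u\notin S$ be a place of
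$F^+$ which splits completely in $L$. Let $T$ be a spherical Hecke
operator at $u$, supported on matrices with unit determinant. Its trace
is a fixed finite linear combination of the $\tr(\gamma|V_\lambda)$,
with $\gamma\in\mathbf U(F^+)$. The only central $\gamma$ which occurs
is $1$. For the others, $\tr(\gamma|V_\lambda)/\dim V_\lambda$ tends to
$0$. So the normalized trace of $T$ tends to $T(1)$. As in \cite{Se},
the Satake parameters $(\beta_i)$ at $u$, taken up to scalars, become
equidistributed for the Plancherel measure. This measure has a density
on the compact torus.

Suppose that the representation $r'$ of an eigenform is reducible on
$G_L$, with a subrepresentation of dimension $j$, where $0<j<N$. The
determinants of this subrepresentation and of $r'$ have a bounded number
of possible Hodge--Tate weights and inertial types. By class field
theory, they lie in a set of characters whose cardinality is bounded
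independently of $\lambda$. So for some subset $Y$ with $j$ elements,
the number
$$\Bigl(\prod_{i\in Y}\beta_i\Bigr)^N\Big/\Bigl(\prod_i\beta_i\Bigr)^j$$
lies in a set of bounded cardinality. Along a subsequence these sets
converge in $\mathbb P^1(\mathbb C)$. The level sets of the displayed
functions have measure zero. Hence the proportion of such eigenforms
tends to $0$.

There is therefore an $r'$ with the required reduction and weights which
is irreducible on $G_L$. It is automorphic and good. By regularity, its
restriction to the identity component of its monodromy group is
multiplicity free. The group $G_F$ permutes the constituents through
$\Gal(L/F)$, so there is only one. Finally, after extension of scalars,
the Lie algebra contains a Sen operator whose eigenvalues have distinct
differences. It is thus spanned by diagonal matrices and by elementary
matrices. Being irreducible, it contains $\mathfrak{sl}_N$. $\Box$

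\subsection{Representations modulo $2$.}\label{mod2}

We use Tate's discriminant method \cite{Ta}, which Moon \cite{Mo}
extended to higher dimensions.

\begin{prop}\label{tate}
For $n\le5$, every semisimple self-dual representation
$G_\Q\to\GL_n(\aF_2)$ unramified outside $2$ is trivial.
\end{prop}

\noindent\emph{Proof.} Characters are trivial, by the Kronecker--Weber
theorem. So a constituent of dimension $2$ takes values in
$\SL_2\subset\Sp_4$. A constituent of dimension $\ge3$ is unique, hence
self-dual. By Fong's lemma it is symplectic, so it has dimension $4$. It
is therefore enough to show that a homomorphism $G_\Q\to\Sp_4(\aF_2)$
unramified outside $2$ cuts out a $2$-extension. Let $L$ be the field it
cuts out.

Work over the completed maximal unramified extension of $\Q_2$. Let $K$
be the maximal tame subextension of the local extension defined by $L$,
and let $e$ be its ramification index. In characteristic $2$, the two
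non-simple positive root groups of $\Sp_4$ are central in the maximal
unipotent subgroup, and the quotient by them is elementary abelian. So
the image of $G_K$ satisfies the identities $x^4=1$ and $[x^2,y]=1$.

The maximal pro-$2$ quotient of $G_K$ is free. In the largest quotient
of a free group satisfying these identities, every element can be
written $\prod x_i^{a_i}\prod_{i<j}[x_i,x_j]^{b_{ij}}$, with $a_i$
modulo $4$ and $b_{ij}$ modulo $2$. These elements are separated by
homomorphisms to the dihedral group of order $8$. Our extension of $K$
thus lies in a compositum of extensions whose groups are subgroups of
this dihedral group. Each of these is contained in a compositum of
quadratic extensions of a quadratic extension $K_1/K$.

The break of $K_1/K$ is some $t\le2e$, and quadratic extensions of $K_1$
have break at most $4e$. The upper breaks over $K$ are therefore at most
$t+(4e-t)/2\le3e$. Over $\Q_2$ they are at most $3$. With $G^u$ the
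upper ramification groups of $L$ at $2$, the $2$-adic valuation of the
different is
$$\int_{-1}^{3}\bigl(1-|G^u|^{-1}\bigr)\,du<4 .$$
So $L$ has root discriminant less than $16$.

By the unconditional bound of Odlyzko and Poitou \cite{Po}, the
logarithm of the root discriminant of a field of degree $d$ is at least
$\gamma+\log4\pi-8.32\,d^{-2/3}$, where $\gamma$ is Euler's constant.
Hence $[L:\Q]<125$. Harbater \cite[\S2]{Ha} proved that a Galois
extension of $\Q$ of degree less than $272$, unramified outside $2$ and
$\infty$, is a $2$-extension. $\Box$

\subsection{Potential automorphy and parity.}\label{pot}

Let $\rho$ be as in Theorem \ref{main}. We recall two facts from
\cite[Proposition 2 and Lemme 1]{W}. A geometric character of conductor
$1$ is a power of $\eps$. A geometric representation of conductor $1$
has a connected monodromy group.

So we may assume that $n\ge2$. The representation $\rho$ is irreducible
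on every open subgroup. It preserves a symmetric or alternating form
$(\ ,\ )$, with multiplier $\nu=\eps^{-w}$. For $n=2$ we take the
alternating form. Say that $\rho$ is \emph{odd} if
$(y,x)=\nu(c)(x,y)$. In that case $\langle x,y\rangle=(x,\rho(c)y)$ is
symmetric, and the restriction of $\rho$ to any imaginary CM field is
good.

\begin{prop}\label{potaut}
Suppose that $\rho$ is odd. If $p=2$, it is automorphic. For every $p$,
it becomes automorphic over a totally real Galois extension $F'$ of
$\Q$.
\end{prop}

\noindent\emph{Proof.} Let $p=2$. Let $r'$ be the $(n-1)$-th symmetric
power of the representation of a cuspidal eigenform of level $1$. Take
its weight so large that $\rho\otimes r'$ is regular. The representation
$r'$ is automorphic (Gelbart--Jacquet, Kim--Shahidi and Kim; see
\cite{NT2}). By Proposition \ref{tate}, $\bar\rho$ and $\bar r'$ are
both trivial. Apply Proposition \ref{tensor} over $\Q(i)$, with $M=M'$
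and $\chi_0=1$, and descend by (b).

Let $p$ be odd. Choose a totally real cyclic extension $M_1/\Q$ of
degree $4n$ in which $2$ is unramified and $p$ splits completely. Let
$\xi$ be a faithful character of its Galois group. The representation
$$\bar\rho\bar\xi\oplus(\bar\rho\bar\xi)^\vee\bar\eps^{\,1-2n}$$
is symplectic, with multiplier $\bar\eps^{\,1-2n}$. By
\cite[Theorem 3.1.2]{BLGGT}, any such representation, irreducible or
not, becomes the reduction of an automorphic representation over a
totally real Galois extension $F'/\Q$. Moreover $F'$ can be taken
linearly disjoint from a given finite extension. We take $F'$, and the
extensions of the next step, disjoint from $M_1(\zeta_{p^\infty})$.

Pass to a quadratic CM extension of $F'$ over which this automorphic
representation stays cuspidal, and apply Proposition \ref{choice} with
$N=2n$ and $h$ large. Then adjoin $\zeta_p$. We get a CM field $F$,
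reached from $F'$ by solvable extensions, and a good automorphic $r'$.
Its monodromy group contains $\SL_{2n}$, the product $\rho\otimes r'$ is
regular, and $r'$ has the same reduction as
$\rho\otimes(\xi\oplus\xi^{-1})$.

Let $M$ and $M'$ be the subextensions of $FM_1/F$ of degrees $2n$ and
$n$. Both $\Ind_M^F(\xi|_{G_M})$ and
$(\xi\oplus\xi^{-1})\otimes\Ind_{M'}^F1$ are the sum of the odd powers
of $\xi$. So Proposition \ref{tensor} applies, with the quadratic
character $\chi_0=\xi|_{G_M}$. We descend to $F'$ by (b). $\Box$

\medskip
The next argument is Calegari's when $n=2$ (\cite{Cal}).

\begin{lemma}\label{odd}
The representation $\rho$ is odd.
\end{lemma}

\noindent\emph{Proof.} If $n$ is odd, the form is symmetric, and
$(\det\rho)^2=\nu^n$ gives $\nu(c)=1$.

If $n$ is even, the derived monodromy group is $\SL_2$ for $n=2$. For
$n=4$ it is $\Sp_4$ or $\mathrm{Sym}^3\SL_2$ in the alternating case,
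and $\mathrm{SO}_4$ in the symmetric case. Let $\rho'$ be, respectively,
$\ad^0\rho$, the summand of dimension $5$ of
$\wedge^2\rho\otimes\nu^{-1}$, or either of its two summands of
dimension $3$. It is irreducible, self-dual and of conductor $1$. It is
also regular: for $n=4$, if the centred weights of $\rho$ are
$\pm a,\pm b$ with $a>b>0$, the weights of $\rho'$ are taken without
repetition from $0,\pm(a+b),\pm(a-b)$.

As $\rho'$ has odd dimension, Proposition \ref{potaut} applies to it.
Taylor \cite{Tay} proved that an irreducible automorphic representation
of odd dimension over a totally real field has trace $\pm1$ on complex
conjugations. So $\tr\rho'(c)=\pm1$.

In the alternating case, $\nu(c)=1$ would make $\rho(c)$ an involution
of $\Sp_n$. Then $\tr\rho'(c)$ would be $3$ for $n=2$, and $5$ or $-3$
for $n=4$. So $\nu(c)=-1$. In the symmetric case write
$\rho(c)=g_1\otimes g_2$ with $g_i\in\GL_2$. Neither $g_i$ is scalar,
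since neither trace is $3$. So $g_i^2=-\det g_i$, and
$\nu(c)=\det g_1\det g_2=1$. $\Box$

\medskip
This proves Theorem \ref{main} for $p=2$, the assertion on ramification
following from (a).

\subsection{Construction of a $2$-adic representation, and conclusion.}
\label{concl}

Let $p$ be odd, and identify $\overline\Q_2$ with $\mathbb C$ too. The
following construction goes back to \cite{W} and \cite{Di}; see also
\cite[5.5]{BLGGT}.

\begin{prop}\label{companion}
There is a semisimple representation
$\rho_2:G_\Q\to\GL_n(\overline\Q_2)$, geometric of conductor $1$ and
pure, with the same Hodge--Tate weights as $\rho$ and the same
characteristic polynomials of Frobenius away from $2p$.
\end{prop}

\noindent\emph{Proof.} Take $F'$ as in Proposition \ref{potaut}, and put
$G=\Gal(F'/\Q)$. For each solvable subgroup $H\subset G$, the
restriction of $\rho$ to $F'^H$ is automorphic by (b). By (a), the
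automorphic representation is unramified everywhere. Let $\sigma_H$ be
its $2$-adic representation. It is pure, unramified outside $2$, and
crystalline above $2$ with the weights of $\rho$. The $\sigma_H$ are
compatible with restriction and conjugation.

The component group of the monodromy group is constant in a compatible
system (Serre; see \cite[5.3]{BLGGT}). So each $\sigma_H$ has a
connected monodromy group. Let $\sigma^i$ be the irreducible
constituents of $\sigma_{\{1\}}$, which are distinct by regularity. Then
$\sigma_H=\bigoplus\sigma_H^i$, with $\sigma^i_H$ extending $\sigma^i$.

Taking $H$ cyclic, we see that $\sigma^i$ is invariant under $G$. The
obstruction to extending it to $G_\Q$ lies in
$H^2(G,\overline\Q_2^\times)$. It vanishes on the Sylow subgroups, so
there is an extension $\tilde\sigma^i$. Write
$\sigma_H^i=\tilde\sigma^i\otimes\eta_H$, with $\eta_H$ a character of
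$H$. The $\eta_H$ are unique, so they are the restrictions of one class
function $\eta$ on $G$. By Brauer's theorem $\eta$ is a virtual
character. It has norm $1$ and $\eta(1)=1$, so it is a character of
degree $1$.

Put $\rho_2^i=\tilde\sigma^i\otimes\eta$ and $\rho_2=\bigoplus\rho_2^i$.
This restricts to $\sigma_H$ for every solvable $H$. Taking for $H$ the
decomposition groups gives all the assertions. $\Box$

\medskip
We have $\rho_2\simeq\rho_2^\vee\eps^{-w}$, so its weights are symmetric
about $-w/2$. The determinant of $\rho_2^i$ is a power of $\eps$. By
purity, the average weight of $\rho_2^i$ is therefore $-w/2$. The
weights of a constituent of dimension at most $2$ are thus symmetric
about $-w/2$. As $n\le5$, there is at most one other constituent, and
its weights are then symmetric too. By regularity,
$\rho_2^i\simeq(\rho_2^i)^\vee\eps^{-w}$ for each $i$.

The case $p=2$ of the theorem now applies to each $\rho_2^i$, and gives
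a cuspidal $\pi^i$ unramified at every prime. By the Chebotarev density
theorem, $\rho\simeq\bigoplus r_\iota(\pi^i)$. Since $\rho$ is
irreducible, there is a single $\pi^i$. Theorem \ref{main} is proved.
$\Box$

\section{Application to representations of low weight.}\label{low}

\begin{cor}
For given Hodge--Tate weights, the number of isomorphism classes of
representations $\rho$ as in Theorem \ref{main} is finite. If the
smallest weight is $0$ and the largest is at most $22$, there are
exactly eleven classes, for every $p$. There is one for each of the
following sets of weights:
$$\begin{array}{ll}
n=1:&(0);\\
n=2:&(0,11),\ (0,15),\ (0,17),\ (0,19),\ (0,21);\\
n=3:&(0,11,22);\\
n=4:&(0,6,13,19),\ (0,4,17,21),\ (0,6,15,21),\ (0,8,13,21).
\end{array}$$
\end{cor}

\noindent\emph{Proof.} For $\pi$ as in Theorem \ref{main}, the
representation $r_\iota(\pi)$ is irreducible. Indeed, the argument at
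the end of \ref{concl} shows that its constituents are essentially
self-dual, hence automorphic. By the theorem of Jacquet and Shalika, a
cuspidal $\pi$ is not a nontrivial isobaric sum. So
$\pi\mapsto r_\iota(\pi)$ is a bijection onto our set of classes.
Finiteness is then Harish-Chandra's theorem. The list is that of
Chenevier and Lannes \cite[Theorem F]{CL}, who determined the algebraic
cuspidal representations of level $1$ and motivic weight at most $22$.
$\Box$

\medskip
For $m\ge3$ odd, let $U_{p,m}$ be the non-split extension of conductor
$1$ of $\Q_p$ by $\Q_p(m)$. The theorem of \cite{W} is contained in the
following statement, with $k=2$ and $k=4$.

\begin{cor}
Let $p$ be any prime, and let $\rho:G_\Q\to\GL_2(E)$ be geometric of
conductor $1$, with weights $(0,k-1)$ and $k\ge2$. Then one of the
following holds:

-- $\rho\simeq E\oplus E(k-1)$;

-- $k\ge4$ is even and $\rho\simeq E\otimes U_{p,k-1}$;

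-- $\rho$ comes from a cuspidal eigenform of level $1$ and weight $k$,
so that $k$ is even, $k\ge12$ and $k\ne14$.
\end{cor}

\noindent\emph{Proof.} If $\rho$ is absolutely irreducible, apply
Theorem \ref{main}. Otherwise its constituents are $1$ and
$\eps^{k-1}$. By Soul\'e's theorem, recalled in \cite[\S1]{W},
$H^1_f(\Q,\Q_p(m))$ has dimension $1$ for $m\ge3$ odd, and is zero for
the other $m$. $\Box$

\section{Geometric representations whose conductor is a power of $2$.}
\label{two}

\begin{prop}
Let $n\le5$, and let $\rho:G_\Q\to\GL_n(\aQp)$ be irreducible, regular
and essentially self-dual, with connected projective monodromy group.
Suppose that $\rho$ is unramified outside $2p$. If $p=2$, suppose that
it is potentially crystalline at $2$. If $p$ is odd, suppose that it is
crystalline at $p$ and potentially unramified at $2$. Then $\rho$ is
automorphic.
\end{prop}

\noindent\emph{Proof.} After a Tate twist, $\det\rho$ has infinite
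order. The monodromy group then contains the scalars, so it is
connected. We repeat \ref{pot} and \ref{concl} with three changes.

First, the multiplier is now $\nu=\eps^{-w}\psi$, where $\psi$ has
finite order and conductor dividing some $2^a$, with $a\ge2$. An odd
$\rho$ is good over any CM field containing $\zeta_{2^a}$. In
Proposition \ref{potaut} we therefore replace $\Q(i)$ by
$\Q(\zeta_{2^a})$ if $p=2$. If $p$ is odd, we adjoin $\zeta_{2^a}$
together with $\zeta_p$, and take the auxiliary fields disjoint from
$M_1(\zeta_{2^ap^\infty})$. Proposition \ref{tate} applies as it stands,
since it makes no hypothesis at $2$. The representations $\rho'$ of
Lemma \ref{odd} satisfy the present hypotheses.

Second, by (a) the representation $\rho_2$ of Proposition
\ref{companion} is now unramified outside $2$ and potentially
crystalline at $2$. It is compatible with $\rho$, so its constituents
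still have connected monodromy groups.

Third, the determinants of these constituents are powers of $\eps$ only
up to characters of finite order. This does not affect the computation
of their average weights. $\Box$

\end{document}
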